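\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{con}{Consequence}[section]
\newcommand{\bp}{\mathbf{P}}
\newcommand{\be}{\mathbf{E}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cy}{\mathcal{Y}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\centerline{\Large\bf The Erd\H os--Taylor law and joint local times}
\medskip
\centerline{\Large\bf of random walk on an arbitrary graph}

\bigskip\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textit{Abstract}: We show that the large local times of a
continuous time random walk on an arbitrary graph are determined by the set
of visited points. Up to an explicit error, and at all times simultaneously,
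the square root of twice the maximal local time equals the expected maximum
of an independent Gaussian free field over the range. We prove corresponding
results for the joint local times of nearby points and for the number of
heavy points. For every transient Markov chain in discrete time we obtain an
almost sure version, with a loop soup in place of the free field.

\section{Introduction and main results}

Let $S_0=o,S_1,S_2,\ldots$ be a Markov chain on a countable set $V$, with
transition probabilities $p(x,y)$. At $x$ the chain is killed with
probability $1-\sum_yp(x,y)$, which may be zero. Its local time and its range
are
\[
\xi(x,n):=\#\{j:\ 0\le j\le n,\ S_j=x\},\qquad
R_n:=\{x\in V:\ \xi(x,n)>0\}.
\]
For simple random walk on $\bz^d$ the maximal local time obeys two classical
laws. Let $\gamma$ be the probability of no return.

\head{Theorem A} (Erd\H os and Taylor \cite{ET}) \textit{If $d\ge3$, then
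$\max_x\xi(x,n)/\log n\to-1/\log(1-\gamma)$ a.s.}

\head{Theorem B} (Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}) \textit{If
$d=2$, then $\max_x\xi(x,n)/(\log n)^2\to1/\pi$ a.s.}

\medskip
Theorem B had been conjectured in \cite{ET}. The possible joint values at two
neighboring points are also known.

\head{Theorem C} (Cs\'aki, F\"oldes and R\'ev\'esz \cite{CFR}) \textit{Let
$d\ge3$, let $e$ be a unit vector, $\alpha=(1-\gamma)/(2-\gamma)$ and
\[
\mathcal B=\{(x,y)\in[0,\infty)^2:\
x\log x+y\log y-(x+y)\log(\alpha(x+y))\le1\}.
\]
Fix $\varepsilon>0$. Almost surely, for large $n$, the pairs
$(\xi(z,\infty),\xi(z+e,\infty))$, $z\in R_n$, lie in
$((1+\varepsilon)\log n)\mathcal B$, and $(j+1,l)$ is such a pair whenever
$(j,l)$ is a lattice point of $((1-\varepsilon)\log n)\mathcal B$.}

\medskip
The joint behavior on more general sets is raised as a problem in \cite{CFR}.
Later work has used the Gaussian free field to study the heavy points of the
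walk. Closest to ours is that of Jego \cite{J}, who extended Theorem B in
continuous time to a class of graphs with logarithmic Green function. See
also Abe \cite{A} and Abe and Biskup \cite{AB} for the plane, and Biskup and
Louidor \cite{BL} for regular trees. In all these results the geometry is
prescribed. For the cover time, on the other hand, there is a law valid on
all graphs.

\head{Theorem D} (Ding, Lee and Peres \cite{DLP}, Ding \cite{D}, Zhai
\cite{Z}) \textit{The expected cover time of a finite connected graph $(V,E)$
is within universal constant factors of $|E|(\be\max_V\varphi)^2$, where
$\varphi$ is the free field pinned at a vertex. The ratio tends to $1$ along
any sequence of graphs whose maximal hitting time is negligible compared with
the cover time.}

\medskip
It is natural to ask whether Theorems A--C are also instances of a law that
needs no geometry. The maximum of $\varphi$ over $V$ cannot be the answer,
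since the walk may see only a small random part of the graph. We prove that
the answer is given by an independent field restricted to the range.

A \textit{network} consists of conductances $c(x,y)=c(y,x)\ge0$ and killing
rates $\kappa(x)\ge0$ with
$\lambda(x):=\kappa(x)+\sum_yc(x,y)\in(0,\infty)$. Its walk has
$p(x,y)=c(x,y)/\lambda(x)$. For simple random walk on a graph, $c=1$ on the
edges, $\kappa=0$ and $\lambda$ is the degree. Let $e_0,e_1,\ldots$ be
independent exponential variables of mean $1$, independent of the walk. The
local time in continuous time and the Green function are
\[
L(x,n):=\frac1{\lambda(x)}\sum_{j\le n:\ S_j=x}e_j,\qquad
G(x,y):=\be_xL(y,\infty).
\]
If $G$ is finite, the \textit{free field} $\varphi$ is the centered Gaussian
field with covariance $G$. On a recurrent graph we use the free field pinned
at $o$, whose covariance is the Green function of the walk killed on hitting
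$o$. For finite $B\subset V$ put
\[
w(B):=\be\max_{x\in B}\varphi(x),\qquad w(\emptyset):=0.
\]
Thus $w(R_n)$ is a function of the set $R_n$ alone.

\begin{theorem}
There is a universal constant $C$ with the following property. Take simple
random walk on any infinite, connected, locally finite graph, a nonempty set
$B\subset V$ and $u\ge1$. Put $w_n:=w(B\cap R_n)$ and
$\sigma_n^2:=1+\max_{x\in R_n}\be\varphi(x)^2$. With probability at least
$1-e^{-u}$, for all $n\ge0$,
\[
\Big|\max_{x\in B}\sqrt{2L(x,n)}-w_n\Big|\le
C\sigma_n\sqrt{u+\log(2+w_n/\sigma_n)+\log\log(3+\sigma_n)}.
\]
In particular,
\begin{equation}
\lim_{n\to\infty}\frac{\max_{x\in B}L(x,n)}{w_n^2}=\frac12
\label{law}
\end{equation}
almost surely on the event that
$w_n/(\sigma_n\sqrt{\log\log(3+\sigma_n)})\to\infty$.
\end{theorem}

We obtain this from a result on joint local times. Fix $k\ge1$ and
$0<\rho\le1$. Let $(x_{i,1},\ldots,x_{i,k})$, $i\in I\subset\mathbb N$, be
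distinct $k$-tuples of points, and let $A_i$ be the set of entries of the
$i$-th tuple. We assume that
\begin{equation}
\bp_x(\text{the chain visits all of $A_i$ before leaving $A_i$})\ge\rho,
\qquad i\in I,\ x\in A_i.
\label{rho}
\end{equation}
Single points always satisfy (\ref{rho}) with $\rho=1$. On a graph of bounded
degree, (\ref{rho}) holds with some $\rho$ for neighboring pairs, for unit
balls, and for all connected sets of at most $k$ points. For a function $f$
on $V$ write
\[
f[i]:=(f(x_{i,1}),\ldots,f(x_{i,k})).
\]
Let $\tau_i$ be the first time $n\ge0$ at which $S_n\in A_i$, and let
$I_n:=\{i:\tau_i\le n\}$, $I_\infty:=\bigcup_nI_n$.

Let $\Psi:=(\varphi_1+\mathrm i\varphi_2)/\sqrt2$, where
$\varphi_1,\varphi_2$ are free fields independent of each other and of the
walk. We compare the two subsets of $[0,\infty)^k$
\[
\cx_n:=\{\sqrt{L(\cdot,n)}\,[i]:\ i\in I_n\},\qquad
\cy_n:=\{|\Psi|[i]:\ i\in I_n\}.
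\]
Distances are taken in the maximum norm $\|\cdot\|$.

\begin{theorem}
Consider any network with $G(x,x)\le\sigma^2$ for all $x$, and assume
{\rm(\ref{rho})}. Let $u\ge1$ and
$\Delta(z):=C\sigma\sqrt{u+\log(2+\|z\|/\sigma)}$, where $C$ is a suitable
constant depending only on $k$ and $\rho$. With probability at least
$1-e^{-u}$, for all $n\ge0$,

\smallskip
{\rm(i)} $\dist(z,\cy_n)\le\Delta(z)$ for every $z\in\cx_n$,

\smallskip
{\rm(ii)} $\dist(z,\cx_n)\le\Delta(z)$ for every $z\in\cy_n$.
\end{theorem}

Without reversibility there is no free field, and a loop soup takes its
place. Give each closed path $(y_0,\ldots,y_j=y_0)$, $j\ge1$, the mass
$j^{-1}\prod_{l<j}p(y_l,y_{l+1})$. The \textit{loop soup} is the Poisson
process with this intensity, taken independent of the chain. Let $\eta(x)$ be
the total number of visits of its loops to $x$, the endpoint $y_j$ not being
counted. Put $g(x):=\be_x\xi(x,\infty)$.

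\begin{theorem}
Consider any Markov chain with $g(x)<\infty$ for all $x$, and assume
{\rm(\ref{rho})}. Let $f_i>0$ satisfy $f_i/\max_{A_i}g\to\infty$ as
$i\to\infty$. Almost surely, as $i\to\infty$ through $I_\infty$,

\smallskip
{\rm(i)} every limit point of $\xi(\cdot,\infty)[i]/f_i$ in $[0,\infty]^k$ is
a limit point of $\eta[i]/f_i$,

\smallskip
{\rm(ii)} every limit point of $\eta[i]/f_i$ in $[0,\infty]^k$ is a limit
point of $\xi(\cdot,\infty)[i]/f_i$.
\end{theorem}

Theorem 1.2 also counts heavy points. Let $Q_n(t)$ and $Q'_n(t)$ be the
numbers of points $x\in R_n$ with $\sqrt{L(x,n)}\ge t$ and with
$|\Psi(x)|\ge t$, respectively.

\begin{con}
Consider any network with $G(x,x)\le\sigma^2$ for all $x$, and let $u\ge1$.
With probability at least $1-e^{-u}$, for all $t\ge0$ and all integers
$n,r\ge0$,
\[
Q_n(t)\ge2^r\ \Longrightarrow\ Q'_n(t')\ge2^r/3,\qquad
Q'_n(t)\ge2^r\ \Longrightarrow\ Q_n(t')\ge2^r/3,
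\]
where $t'=t-C\sigma\sqrt{u+\log(2+t/\sigma)+\log(2+r)}$ and $C$ is universal.
\end{con}

To illustrate how $w_n$ is computed, we recover Theorem B together with its
analogue for a line. Bounds for the latter were given in \cite{CFRs}.

\begin{con}
Let $\Gamma=\bz^2$ and $d=2$, or let $\Gamma$ be the set of lattice points on
a line through the origin with rational direction and $d=1$. For simple
random walk on $\bz^2$,
\[
\max_{x\in\Gamma}\xi(x,n)=\frac d{2\pi}(\log n)^2
+O\big((\log n)^{3/2}(\log\log n)^{1/2}\big)\qquad{\rm a.s.}
\]
\end{con}

\head{Remark 1.1} Theorems 1.1 and 1.2 concern $L$. Passing from
$\sqrt{\lambda L}$ to $\sqrt\xi$ costs $O(\sqrt{\log n})$ by Lemma 2.1. This
is harmless in $\bz^2$, but not in $\bz^d$, $d\ge3$, where the constants in
discrete and continuous time differ. Theorem 1.3 applies to $\xi$ itself.

\head{Remark 1.2} The proofs exchange excursions between the chain and the
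loop soup. The invariance of loop soups under such rewiring is known, see Le
Jan \cite{LJ,LJ2} and Werner \cite{W}; Lemma 2.4 is a form of it. Related
reconstructions of a path from its occupation field appear in \cite{D} and
\cite{LST}. We rewire at the first place along the walk where the combined
local time has a prescribed size. This compares probabilities up to a
polynomial factor. To obtain Theorem 1.2(ii), we then cut the walk into many
trials by stopping it on level sets of auxiliary free fields.

\section{Preliminary facts and results}

In Lemmas 2.1 and 2.4 and in Section 3 the chain need not be reversible. If
it does not come from a network, define $L$ and $G$ with $\lambda\equiv1$.
Unless recurrent graphs are mentioned, we assume $g<\infty$. The constant $C$
may change from one occurrence to the next.

\begin{lemma}
{\rm(a)} For any starting point, $\be\xi(y,\infty)\le g(y)$ and
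$\bp(L(y,\infty)>t)\le e^{-t/G(y,y)}$.

{\rm(b)} The union of the sets $A_i$ containing a given point has at most
$k/\rho$ elements. In particular every $I_n$ is finite.

{\rm(c)} For any chain, recurrent or not,
$\sup_x|\sqrt{\xi(x,n)}-\sqrt{\lambda(x)L(x,n)}|=O(\sqrt{\log n})$ a.s.
\end{lemma}

\noindent\textbf{Proof.} Given that $y$ is hit, $\xi(y,\infty)$ is geometric
with mean $g(y)$ and $L(y,\infty)$ is exponential with mean $G(y,y)$. This
gives (a). For (b), start the chain at the given point. By (\ref{rho}), each
element of the union is among the first $k$ distinct points visited with
probability at least $\rho$. For (c), Chernoff's bound gives
$\bp(|\sqrt{e_1+\cdots+e_j}-\sqrt j|>t)\le2e^{-t^2}$. Condition on the path,
take $t^2=3\log n$, sum over $R_n$ and use the Borel--Cantelli lemma. $\Box$

\begin{lemma}
Consider a network with $G(x,x)\le\sigma^2$. Let $\Phi,\Phi_1,\ldots,\Phi_m$
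be real functions of finitely many coordinates of $\Psi$, each $1$-Lipschitz
in the maximum norm. Then for $t\ge0$ and finite nonempty $B$,
\begin{gather}
\bp(\Phi-\be\Phi\ge t)\le e^{-t^2/\sigma^2},\label{conc}\\
\be\max_{r\le m}\Phi_r\le\max_{r\le m}\be\Phi_r+\sigma\sqrt{\log m},
\label{union}\\
w(B)\le\sqrt2\,\be\max_B|\Psi|\le w(B)+2\sigma.\label{real}
\end{gather}
\end{lemma}

\noindent\textbf{Proof.} As a function of the underlying independent standard
normal variables, $\Phi$ has Lipschitz constant at most $\sigma/\sqrt2$.
Hence $\be e^{a(\Phi-\be\Phi)}\le e^{a^2\sigma^2/4}$ for all real $a$
\cite[Theorem 5.5]{BLM}, which gives (\ref{conc}) and (\ref{union}).

Next, $\sqrt2|\Psi(x)|$ is the maximum over $\vartheta$ of
$\varphi_1(x)\cos\vartheta+\varphi_2(x)\sin\vartheta$. The lower bound in
(\ref{real}) follows. The increments of this process have variance
\[
\be(\varphi(x)-\varphi(y))^2+2G(x,y)(1-\cos(\vartheta-\vartheta')).
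\]
This is at most the corresponding variance for
$\varphi(x)+\sigma(\zeta_1\cos\vartheta+\zeta_2\sin\vartheta)$, where
$\zeta_1,\zeta_2$ are further independent standard normal variables. The
Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AT} gives the upper bound.
$\Box$

\medskip
For $D\subset V$ let $\theta$ be the first time $n\ge0$ with
$S_n\in V\setminus D$. The walk killed at time $\theta$ is the walk of a
network on $D$ with the same $\lambda$. Denote its Green function by $G_D$.
Suppose that $\be\varphi^2$ is bounded on the outer boundary of $D$, and that
$D\ne V$ in the case of a recurrent graph. Put
\begin{equation}
h(x):=\be_x(\varphi(S_\theta);\ \theta<\infty),\label{harm}
\end{equation}
where only the walk is averaged. After killing we set $h(S_n)=0$.

\begin{lemma}
On $D$, the field $\varphi-h$ is centered Gaussian with covariance $G_D$. For
fixed $\varphi$, the sequence $h(S_n)$ agrees for $n<\theta$ with the
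martingale $\be(\varphi(S_\theta)1_{\{\theta<\infty\}}\mid S_0,\ldots,S_n)$.
\end{lemma}

\noindent\textbf{Proof.} The second statement is the Markov property. Let $K$
be the covariance of $\varphi$. Then
\[
K(x,z)-\be_x(K(S_\theta,z);\ \theta<\infty)=G_D(x,z)-a(x).
\]
If $K=G$, this holds with $a=0$ by the Markov property. In the recurrent case
it holds with $a(x)=G_D(x,o)$ by optional stopping, since $K(\cdot,z)$ is
bounded and has Laplacian $1_{\{o\}}-1_{\{z\}}$. Now apply the same operation
in the variable $z$. It leaves $G_D$ unchanged. It removes $a(x)$, because
$\theta<\infty$ a.s.\ in the recurrent case. $\Box$

\medskip
Give each visit of a loop to $x$ an independent exponential holding time of
mean $1/\lambda(x)$. At every $x$ add one extra holding time with this law,
which does not count as a visit. Let $\ell(x)$ be the sum of these
$\eta(x)+1$ times.

\head{Theorem E} (Le Jan \cite{LJ}) \textit{In a network with finite $G$, the
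fields $\ell$ and $|\Psi|^2$ have the same law.}

\medskip
The case of infinite $V$ follows from the finite case by exhaustion.

The \textit{record} of a piece of path lists the number of visits to each
point, the holding time spent at each point, and the number of jumps along
each directed edge. Records are added and compared coordinatewise. Let
$\Lambda$ be the record of the whole chain, with holding times
$e_j/\lambda(S_j)$. Let $H$ be the total record of the loop soup, including
the extra holding times. Thus $\Lambda$ contains $\xi(\cdot,\infty)$ and
$L(\cdot,\infty)$, while $H$ contains $\eta$ and $\ell$. Write $\delta_y$ for
the record consisting of one unit of time at $y$ and nothing else.

\begin{lemma}
Fix $y\in V$. Given that the chain visits $y$, the pair $(\Lambda,H)$ can be
represented as
\begin{equation}
\begin{aligned}
\Lambda&=\Lambda'+U_0T\delta_y+\sum_{j=1}^N\omega_j1_{\{U_j<U_0\}},\\
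H&=H'+(1-U_0)T\delta_y+\sum_{j=1}^N\omega_j1_{\{U_j>U_0\}}.
\end{aligned}
\label{pool}
\end{equation}
Here $U_0,U_1,\ldots$ are independent and uniform on $[0,1]$, and independent
of $(\Lambda',H',T,N,(\omega_j))$. Each of the records $\Lambda'$, $\omega_j$
has one visit and no time at $y$. The record $H'$ has no visit or time at $y$
and no jump from $y$.

Moreover, $\be\eta(y)<g(y)$, and $\ell(y)$ is exponential with mean $G(y,y)$.
\end{lemma}

\noindent\textbf{Proof.} Let $r<1$ be the probability of return to $y$. An
excursion is the path from $y$ until its first return, conditioned on
returning. In its record we count one visit to $y$ and omit the holding time
there.

After reaching $y$ the chain makes $N_1$ independent excursions, where
$\bp(N_1=j)=(1-r)r^j$. Its time $T_1$ at $y$ is the sum of $N_1+1$ holding
times. The remainder $\Lambda'$ of its record is independent of all this.

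The loops with exactly $j$ visits to $y$ have total mass $r^j/j$, and under
the normalized measure such a loop consists of $j$ independent excursions.
Since
\[
\exp\sum_{j\ge1}\frac{r^j}j(z^j-1)=\frac{1-r}{1-rz},
\]
the number $N_2=\eta(y)$ of excursions in the soup has the law of $N_1$.
Hence $N_2$, $T_2=\ell(y)$ and these excursions form an independent copy of
the corresponding objects for the chain. The remainder $H'$ is independent of
them. This also proves the last statement.

The variables $T_1,T_2$ are independent exponentials with the same mean.
Given them, $N_1,N_2$ are independent Poisson variables with means
$r\lambda(y)T_1$ and $r\lambda(y)T_2$. Therefore $U_0:=T_1/(T_1+T_2)$ is
uniform and independent of $(T,N):=(T_1+T_2,N_1+N_2)$. Given $U_0,T,N$, the
variable $N_1$ is binomial with parameters $N$ and $U_0$. As the excursions
are i.i.d., we get (\ref{pool}). $\Box$

\section{The basic inequalities}

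We treat continuous and discrete time together. Let $(X,Y,\iota)$ denote
either $(L(\cdot,\infty),\ell,0)$ or $(\xi(\cdot,\infty),\eta,1)$. Put
$Z:=X+Y$ and fix $0<\varepsilon<1$.

\begin{lemma}
Let $A$ be finite, let the chain start at $x\in A$, and let $E$ be a
measurable set of records. Then
\begin{equation}
\bp(\Lambda+H\in E,\ X\le\iota+\varepsilon Z\text{ on }A)\ge
\varepsilon^{|A|}\,\bp(\Lambda+H\in E).\label{t1}
\end{equation}
Suppose further that, for every record in $E$, each point of $A$ can be
reached from $x$ by jumps inside $A$ which occur in that record. Then
\begin{equation}
\bp(\Lambda+H\in E,\ Y\le\varepsilon Z\text{ on }A)\ge
(\varepsilon/2)^{|A|}\,\bp(\Lambda+H\in E).\label{t2}
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} In (\ref{pool}) condition on everything except the
uniform variables. Then $\Lambda+H$ is fixed, and $\Lambda$ is an increasing
function of the independent variables $U_0,-U_1,\ldots,-U_N$. By Harris'
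inequality, two events which are both increasing, or both decreasing, in
$\Lambda$ for fixed $\Lambda+H$ are conditionally nonnegatively correlated.
We use this with the following three events.

(1) The event $X(y)\le\iota+\varepsilon Z(y)$ is decreasing and has
conditional probability at least $\varepsilon$. In continuous time it is the
event $U_0\le\varepsilon$. In discrete time $Z(y)=N+1$ and $X(y)-1$ is
uniform on $\{0,\ldots,N\}$.

(2) The event $Y(y)\le\varepsilon Z(y)$ is increasing and, for the same
reason, has conditional probability at least $\varepsilon$.

(3) Suppose that $\Lambda+H$ contains a jump from $y$ to $y'$. The event that
$\Lambda$ contains such a jump is increasing. Its conditional probability is
at least $1/2$, since the jump belongs to $\Lambda'$ or to some $\omega_j$.

To prove (\ref{t1}), impose condition (1) at the points $y\in A$ one after
another, each time using (\ref{pool}) at the current point. The conditions
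imposed earlier are decreasing, and the new one is automatic if the chain
misses $y$. So each step retains at least the fraction $\varepsilon$ of the
probability.

To prove (\ref{t2}), split $E$ according to which jumps inside $A$ occur. On
each part we can list $A$ as $y_1=x,y_2,\ldots$ in such a way that
$\Lambda+H$ contains a jump to each $y_j$, $j\ge2$, from a specified earlier
point. Require successively that $\Lambda$ contain these jumps. At each step
the previous requirements ensure that the chain visits the point from which
the jump is made. Hence (3) applies, and at least half of the probability is
retained. After these steps the chain visits all of $A$, and we impose (2) at
each point. All the conditions are increasing, so (\ref{t2}) follows. $\Box$

\medskip
The next lemma lets the set $A$ be random, at no further cost. Say that $A_i$
is \textit{covered at once} if $\tau_i<\infty$ and, from time $\tau_i$ on,
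the chain visits all of $A_i$ before leaving it.

\begin{lemma}
Let $F_i\subset[0,\infty)^k$ be Borel sets, possibly empty, and let
$\nu\le\infty$ be a stopping time of $(S_n)$. For any starting point,
\begin{multline}
\bp(\exists i:\ \tau_i<\nu,\ Z[i]\in F_i,\
X\le\iota+\varepsilon Z\text{ on }A_i)\\
\ge\varepsilon^k\,\bp(\exists i:\ \tau_i<\nu,\ Z[i]\in F_i),\label{b1}
\end{multline}
\begin{multline}
\bp(\exists i:\ \tau_i<\infty,\ Z[i]\in F_i,\
Y\le\varepsilon Z\text{ on }A_i)\\
\ge(\varepsilon/2)^k\,
\bp(\exists i:\ A_i\text{ is covered at once},\ Z[i]\in F_i).\label{b2}
\end{multline}
\end{lemma}

\noindent\textbf{Proof.} For (\ref{b1}), call $i$ admissible if $\tau_i<\nu$
and $Z[i]\in F_i$. Among the admissible indices select the one for which
$(\tau_i,i)$ is lexicographically smallest.

Fix $n$ and $i$, and condition on $S_0,\ldots,S_n,e_0,\ldots,e_{n-1}$, with
$\tau_i=n<\nu$. Let $\Lambda$ now be the record of the chain from time $n$
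on. The indices $j$ with $\tau_j\le n$ are known, and $Z$ is a known function
of $\Lambda+H$. So the event that $i$ is selected has the form
$\{\Lambda+H\in E\}$. Since $A_i$ was not visited before time $n$, the values
of $X$ on $A_i$ are those given by $\Lambda$. Apply (\ref{t1}), take
expectations, and sum over $n$ and $i$. The events being summed are disjoint,
and (\ref{b1}) follows.

For (\ref{b2}), take $\nu=\infty$ and add one condition to admissibility:
each point of $A_i$ can be reached from $S_{\tau_i}$ by jumps inside $A_i$
made by the chain or by the loops. This holds if $A_i$ is covered at once.
The selection event again has the form $\{\Lambda+H\in E\}$, and $E$ now
satisfies the hypothesis of (\ref{t2}). Conclude as before. $\Box$

\section{Proof of Theorems 1.2 and 1.3, Parts (i)}

We first fix the notation for both parts of Theorem 1.2. Choose
$\beta=\beta(k,\rho)\ge1$ such that
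\begin{equation}
ke^{-\beta^2}\le\frac\rho2,\qquad
\Big(2+\frac{k^2}\rho\Big)e^{-\beta^2}+\frac1{\rho\beta^2}\le\frac12,
\label{beta}
\end{equation}
and put $b:=\beta\sigma$. For a point $v$ of the grid $\{0,b,2b,\ldots\}^k$
define
\[
\varepsilon:=\frac b{2\|v\|+3b},\qquad
q:=\frac\rho8\Big(\frac\varepsilon2\Big)^k,
\]
\[
s:=C_1(u+\log(2+\|v\|/\sigma)),\qquad t:=\sigma\sqrt s,\qquad
m:=\lceil s/q\rceil.
\]
These quantities depend on $v$. As $1/q\le C(2+\|v\|/\sigma)^k$, we can
choose $C_1=C_1(k,\rho)$ so large that
\begin{equation}
t\ge5b,\qquad \varepsilon^{-k}\le m+k\le e^{s/2},\qquad
\sum_ve^{-s/2}\le\frac{e^{-u}}{10}.\label{par}
\end{equation}
For finite $J\subset I$ let
\[
d(J):=\min_{i\in J}\big\||\Psi|[i]-v\big\|,\qquad \bar d(J):=\be\, d(J),
\]
both being infinite for $J=\emptyset$. They decrease as $J$ grows, and Lemma
2.2 applies to $\pm d(J)$. We claim that
\begin{gather}
\bp(\exists n:\ \bar d(I_n)<2t,\ d(I_n)>3t)\le e^{-s},\label{g1}\\
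\bp(\exists n:\ \bar d(I_n)\ge2t,\ d(I_n)\le t)\le e^{-s}.\label{g2}
\end{gather}
Indeed, condition on the walk. For (\ref{g1}) apply (\ref{conc}) at the first
$n$ with $\bar d(I_n)<2t$. For (\ref{g2}) apply it at the earlier times, and
note that the events $\{d(I_n)\le t\}$ increase with $n$.

\begin{lemma}
For every grid point $v$,
\[
\bp(\exists n:\ \bar d(I_n)\ge2t,\ \dist(v,\cx_n)\le b)\le4e^{-s/2}.
\]
\end{lemma}

\noindent\textbf{Proof.} Denote this probability by $P$, and let $\nu$ be the
first $n$ with $\bar d(I_n)<2t$. Stop at the first $n<\nu$ at which some
$i\in I_n$ satisfies $\|\sqrt{L(\cdot,n)}[i]-v\|\le b$, and take the least
such $i$. By Lemma 2.1(a) and (\ref{beta}), with conditional probability at
least $1/2$ the rest of the walk adds at most $b^2$ to the local time at each
point of $A_i$. Given the whole walk, $\ell\le b^2$ on $A_i$ with probability
at least $1/2$. Therefore, with $Z=L(\cdot,\infty)+\ell$,
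\[
P/4\le\bp(\exists i:\ \tau_i<\nu,\ \|\sqrt Z[i]-v\|\le3b).
\]
If such an $i$ also satisfies $L(\cdot,\infty)\le\varepsilon Z$ on $A_i$,
then on $A_i$
\[
0\le\sqrt Z-\sqrt\ell\le\varepsilon\sqrt Z\le\varepsilon(\|v\|+3b)\le b.
\]
Hence (\ref{b1}) gives
\[
P/4\le\varepsilon^{-k}\,
\bp(\exists i:\ \tau_i<\nu,\ \|\sqrt\ell[i]-v\|\le4b).
\]
By Theorem E and (\ref{g2}) the last probability is at most $e^{-s}$. Now use
(\ref{par}). $\Box$

\head{Proof of Theorem 1.2(i).} Exclude the events in Lemma 4.1 and
(\ref{g1}) for all grid points. By (\ref{par}) their total probability is at
most $e^{-u}/2$. Let $z\in\cx_n$, and round its coordinates down to obtain a
grid point $v$. Then $\bar d(I_n)<2t$, so $d(I_n)\le3t$ and
$\dist(z,\cy_n)\le3t+b\le4t$. Since $\|v\|\le\|z\|$, this is at most
$\Delta(z)$. $\Box$

\head{Proof of Theorem 1.3(i).} In the proof of Theorem 1.3,
$\varepsilon\in(0,1)$ is arbitrary, $\xi$ stands for $\xi(\cdot,\infty)$, and
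$Z=\xi+\eta$. Metrize $[0,\infty]^k$ by applying $x\mapsto x/(1+x)$ to each
coordinate and taking the maximum norm. A point moves by at most
$\varepsilon$ if its coordinates are changed by at most $\varepsilon$, or are
multiplied by factors in $[1-\varepsilon,1]$. Let $F^\varepsilon$ be the
closed $\varepsilon$-neighborhood of a Borel set $F$, and put
\[
\mathcal A_j(F):=\{\exists i\in I_\infty:\ i\ge j,\ \xi[i]/f_i\in F\},\qquad
\mathcal A(F):=\bigcap_j\mathcal A_j(F).
\]
Define $\mathcal A'_j(F)$ and $\mathcal A'(F)$ in the same way with $\eta$ in
place of $\xi$. Take $j$ so large that
\begin{equation}
k\max_{A_i}g\le\rho\varepsilon f_i/2\qquad\text{for all }i\ge j.\label{large}
\end{equation}
In particular $\varepsilon f_i\ge1$ for these $i$.

On $\mathcal A_j(F)$ take the least index $i$ realizing the event. It is
independent of $\eta$. By Markov's inequality and (\ref{large}),
$\eta\le\varepsilon f_i$ on $A_i$ with conditional probability at least
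$1/2$, and then $Z[i]/f_i\in F^\varepsilon$. Moreover,
$Z[i]/f_i\in F^\varepsilon$ and $\xi\le1+\varepsilon Z$ on $A_i$ together
imply $\eta[i]/f_i\in F^{3\varepsilon}$. Applying (\ref{b1}) and letting
$j\to\infty$, we get for every $x$
\begin{equation}
\bp_x(\mathcal A(F))\le2\varepsilon^{-k}\,
\bp_x(\mathcal A'(F^{3\varepsilon})).\label{io1}
\end{equation}

The numbers of copies of the different loops in the soup are independent, and
changing finitely many of them does not affect $\mathcal A'(F)$, by Lemma
2.1(b). By Kolmogorov's zero--one law, the conditional probability $\pi_F$ of
$\mathcal A'(F)$ given the chain is $0$ or $1$. Also by Lemma 2.1(b), neither
$\pi_F$ nor $1_{\mathcal A(F)}$ changes when finitely many initial steps of
the chain are deleted. Put $x=S_n$ in (\ref{io1}), both sides being zero
after killing, and let $n\to\infty$. The Markov property and martingale
convergence give
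\[
1_{\mathcal A(F)}\le2\varepsilon^{-k}\pi_{F^{3\varepsilon}}\qquad{\rm a.s.}
\]
Thus $\mathcal A(F)$ almost surely implies $\mathcal A'(F^{3\varepsilon})$.
Let $F$ run through a countable base of balls and $\varepsilon$ through the
rationals. $\Box$

\section{Proof of Theorems 1.2 and 1.3, Parts (ii)}

We return to the notation fixed at the beginning of Section 4. In the next
two lemmas $v$ is a grid point with $\|v\|\ge5t$, and $a:=4t$. Thus
$a+b\le\|v\|$.

A \textit{trial} with index set $J\subset I$ is the following experiment.
Take an independent copy $\Psi'$ of $\Psi$ and put
\[
D:=V\setminus\bigcup\{A_i:\ i\in J,\ \||\Psi'|[i]-v\|\le a\}.
\]
Run the walk until the time $\theta\le\infty$ at which it first hits
$V\setminus D$. Let $X$ be the local time $L$ collected strictly before
$\theta$. The trial \textit{succeeds} if some $i\in J$ with $\tau_i<\theta$
satisfies $\|\sqrt X[i]-v\|\le a+5b$.

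\begin{lemma}
For every $J$ and every starting point,
\[
\bp(\theta<\infty\text{ and the trial does not succeed})\le1-q.
\]
\end{lemma}

\noindent\textbf{Proof.} Put $J_n:=J\cap I_n$. Let $\nu$ be the first $n$
with $d(J_n)\le a+2b$, and let $\bar\nu$ be the first $n$ with
$\bar d(J_n)\le a+b$. Note that $\theta$ is the first $n$ at which the
analogue of $d(J_n)$ for $\Psi'$ is at most $a$. Conditioning on the walk as
in (\ref{g1}) and (\ref{g2}), we get
\[
\bp(\theta<\nu)\le\bp(\theta<\bar\nu)+\bp(\bar\nu<\nu)\le2e^{-\beta^2}.
\]

If $\nu<\infty$, let $j$ be the least index in $J_\nu$ with
$\||\Psi|[j]-v\|\le a+2b$. Then $\tau_j=\nu$, and $j$ is independent of
$\Psi'$. If $A_j\not\subset D$, then $|\Psi'(y)|\ge\|v\|-a\ge b$ at some
point $y$ of a set $A_i$ which meets $A_j$. By Lemma 2.1(b) there are at most
$k^2/\rho$ candidates for $y$. So the event
$\mathcal E:=\{\nu<\theta,\ A_j\subset D\}$ satisfies
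\begin{equation}
\bp(\mathcal E)\ge\bp(\theta<\infty)-(2+k^2/\rho)e^{-\beta^2}.\label{e1}
\end{equation}

Define $h$ by (\ref{harm}) with $\Psi$ in place of $\varphi$. Given both
fields, $\nu$ is a stopping time. On $\mathcal E$ the walk goes on to visit
all of $A_j$ before $\theta$ with probability at least $\rho$. By Lemma 2.3
and Doob's inequality,
\begin{equation}
\begin{aligned}
\rho\,\bp\Big(\mathcal E,\ \max_{A_j}|h|>b\Big)
&\le\bp\Big(\sup_{n<\theta}|h(S_n)|>b\Big)\\
&\le b^{-2}\,\be(|\Psi(S_\theta)|^2;\ \theta<\infty)\le\beta^{-2}.
\end{aligned}
\label{e2}
\end{equation}
The last step uses that $\Psi$ is independent of the walk and of $\Psi'$.
Combine (\ref{e1}), (\ref{e2}) and (\ref{beta}). With probability at least
$\bp(\theta<\infty)-1/2$ there is a $j\in J$ such that
\begin{equation}
\tau_j<\theta,\qquad A_j\subset D,\qquad
\big\||\Psi-h|[j]-v\big\|\le a+3b.\label{e3}
\end{equation}

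Now condition on $\Psi'$ and consider the network on $D$, with the tuples
$j\in J$ for which $A_j\subset D$. They still satisfy (\ref{rho}). The total
local time of its walk is $X$. Let $Y$ be the field $\ell$ of an independent
loop soup on $D$, and let $Z=X+Y$. By Lemma 2.3 and Theorem E we may replace
$|\Psi-h|$ by $\sqrt Y$ in (\ref{e3}).

Given $Y$, stop the walk when it first meets one of these sets $A_j$ with
$\|\sqrt Y[j]-v\|\le a+3b$, and take the least such $j$. By (\ref{rho}),
Lemma 2.1(a) and (\ref{beta}), with conditional probability at least $\rho/2$
this set is covered at once and $X\le b^2$ on it. In that case
$\|\sqrt Z[j]-v\|\le a+4b$. If an index $i$ satisfies this last inequality
and $Y\le\varepsilon Z$ on $A_i$, then on $A_i$
\[
0\le\sqrt Z-\sqrt X\le\varepsilon(\|v\|+a+4b)\le b.
\]
Applying (\ref{b2}) and averaging over $\Psi'$, we obtain
\[
\bp(\text{the trial succeeds})\ge
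\frac\rho2\Big(\frac\varepsilon2\Big)^k\Big(\bp(\theta<\infty)-\frac12\Big).
\]
If $\bp(\theta<\infty)\ge3/4$, this is at least $q$. Otherwise
$\bp(\theta<\infty)<3/4\le1-q$. The lemma holds in both cases. $\Box$

\begin{lemma}
For every grid point $v$ with $\|v\|\ge5t$,
\[
\bp(\exists n:\ \bar d(I_n)<2t,\ \dist(v,\cx_n)>6t)\le2e^{-s/2}.
\]
\end{lemma}

\noindent\textbf{Proof.} Put $\theta_0=0$ and $I_{-1}=\emptyset$. We perform
$m$ consecutive trials along the walk, with independent fields
$\Psi'_1,\ldots,\Psi'_m$. The $r$-th trial starts at time $\theta_{r-1}$,
uses the index set $I\setminus I_{\theta_{r-1}-1}$, and ends at time
$\theta_r\ge\theta_{r-1}$. If $\theta_{r-1}=\infty$, put $\theta_r=\infty$.
By Lemma 5.1 and the strong Markov property, the probability that
$\theta_m<\infty$ and no trial succeeds is at most $(1-q)^m\le e^{-s}$.

Consider the first trial which ends in finite time and succeeds, and the
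least index $i$ responsible for the success. The set $A_i$ had not been
visited before this trial. Except with probability $ke^{-s}$, the walk adds
at most $t^2$ to the local time at each point of $A_i$ after the trial. So,
outside an event of probability $(k+1)e^{-s}$,
\begin{equation}
\dist(v,\cx_n)\le a+5b+t\le6t\qquad\text{for all }n\ge\theta_m.
\label{after}
\end{equation}

It remains to show that the trials end soon enough. Define times depending on
the walk alone by $\nu_0=0$ and
\[
\nu_r:=\min\{n\ge\nu_{r-1}:\ \bar d(I_n\setminus I_{\nu_{r-1}-1})\le3t\},
\]
with $\min\emptyset=\infty$. Condition on the walk and use (\ref{conc}).
Except with probability $me^{-s}$, for every $r\le m$ with $\nu_r<\infty$
there is an $i\in I_{\nu_r}\setminus I_{\nu_{r-1}-1}$ with
$\||\Psi'_r|[i]-v\|\le a$. If $\theta_{r-1}\le\nu_{r-1}$, this $i$ belongs to
the index set of the $r$-th trial, and so $\theta_r\le\tau_i\le\nu_r$. By
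induction, $\theta_m\le\nu_m$.

Finally, suppose that $n<\nu_m$, say $\nu_{r-1}\le n<\nu_r$. Then $I_n$ is
the union of the sets $I_{\nu_l-1}\setminus I_{\nu_{l-1}-1}$, $1\le l<r$, and
$I_n\setminus I_{\nu_{r-1}-1}$. There are at most $m$ of them, and each has
$\bar d>3t$. By (\ref{union}), applied to $-d$, and by (\ref{par}),
\[
\bar d(I_n)\ge3t-\sigma\sqrt{\log m}\ge2t.
\]
Hence $\bar d(I_n)<2t$ implies $n\ge\nu_m\ge\theta_m$, and (\ref{after})
applies. The exceptional events have total probability at most
$(m+k+1)e^{-s}\le2e^{-s/2}$. $\Box$

\head{Proof of Theorem 1.2(ii).} Let $i_0\in I_\infty$ be the index for which
$(\tau_i,i)$ is smallest, and let $t_0$ be the value of $t$ at $v=0$. Exclude
the event that $L(\cdot,\infty)>t_0^2$ somewhere on $A_{i_0}$. Exclude also
the events in (\ref{g2}) and Lemma 5.2 for all relevant grid points. By Lemma
2.1(a) and (\ref{par}), the total probability excluded is at most $e^{-u}/2$.

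Let $z\in\cy_n$, and round it down to a grid point $v$. Then
$d(I_n)\le b\le t$, so $\bar d(I_n)<2t$. If $\|v\|\ge5t$, we conclude that
$\dist(z,\cx_n)\le6t+b\le7t$. Otherwise $\|z\|\le6t$, while $i_0\in I_n$
gives a point of $\cx_n$ of norm at most $t_0\le t$. So again
$\dist(z,\cx_n)\le7t\le\Delta(z)$. $\Box$

\head{Proof of Theorem 1.3(ii).} Use the notation of the proof of Theorem
1.3(i), and assume (\ref{large}). Given $\eta$, stop the chain when it first
meets a set $A_i$ with $i\ge j$ and $\eta[i]/f_i\in F$, and take the least
such $i$. By (\ref{rho}), Lemma 2.1(a) and Markov's inequality, with
conditional probability at least $\rho/2$ this set is covered at once and
$\xi\le\varepsilon f_i$ on it. Then $Z[i]/f_i\in F^\varepsilon$. Applying
(\ref{b2}) and letting $j\to\infty$, we get for every $x$
\[
\frac\rho2\Big(\frac\varepsilon2\Big)^k\bp_x(\mathcal A'(F))\le
\bp_x(\mathcal A(F^{2\varepsilon})).
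\]
The argument following (\ref{io1}) shows that $\mathcal A'(F)$ almost surely
implies $\mathcal A(F^{2\varepsilon})$, and we finish as there. $\Box$

\section{Proof of Theorem 1.1 and of the Consequences}

\begin{lemma}
Consider a network with $G(x,x)\le\sigma^2$ for all $x$, a set $B\subset V$
and $u\ge1$. With probability at least $1-2e^{-u}$, for all $n$,
\[
\Big|\max_{x\in B}\sqrt{2L(x,n)}-w(B\cap R_n)\Big|\le
C\sigma\sqrt{u+\log(2+w(B\cap R_n)/\sigma)}.
\]
Here $C$ is universal, and a maximum over the empty set is zero.
\end{lemma}

\noindent\textbf{Proof.} Let $M_n$ and $M'_n$ be the maxima of
$\sqrt{L(\cdot,n)}$ and $|\Psi|$ over $B\cap R_n$. Apply Theorem 1.2 to the
single points of $B$. It gives $M_n\le M'_n+\Delta(M_n)$ and
$M'_n\le M_n+\Delta(M'_n)$. The first inequality implies
$M_n\le2M'_n+C\sigma\sqrt u$, and therefore $|M_n-M'_n|\le C\Delta(M'_n)$ for
all $n$.

By Markov's inequality, outside an event of probability $2e^{-u}$, this
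statement has conditional probability at least $1/2$ given the walk and its
holding times. For each $n$, by (\ref{conc}) and (\ref{real}), the inequality
$|\sqrt2M'_n-w(B\cap R_n)|\le5\sigma$ has conditional probability greater
than $1/2$. So for each $n$ some realization of $\Psi$ satisfies both, and
the lemma follows. $\Box$

\head{Proof of Theorem 1.1.} For $j=0,1,\ldots$ put $s=2^j$,
$u_j=u+3+2\log(j+2)$ and $D=\{x:\be\varphi(x)^2\le s^2\}$. We consider only
those $j$ for which $o\in D$.

The variance of $\varphi(x)-\varphi(y)$ is the effective resistance between
$x$ and $y$, wired at infinity in the transient case. For neighbors it is at
most $1$. Hence $\be\varphi^2\le4s^2$ on the outer boundary of $D$. On a
recurrent graph the resistance from $o$ is unbounded, so $D\ne V$. By Lemma
2.3, $G_D(x,x)=\be(\varphi(x)-h(x))^2\le9s^2$. Thus Lemma 6.1 applies to the
network on $D$ and the set $B\cap D$, with $\sigma=3s$ and with $u_j$ in
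place of $u$. Denote by $w_D$ the function $w$ of this network.

For $n<\theta$, Lemma 2.3 gives
\[
|w(B\cap R_n)-w_D(B\cap R_n)|\le
h^*:=\be\Big(\sup_{l<\theta}|h(S_l)|\ \Big|\ S_0,S_1,\ldots\Big).
\]
Apply Doob's $L^2$ inequality to the convex function $\exp(x^2/(32s^2))$ of
the martingale in Lemma 2.3. Together with Jensen's inequality this yields
\[
\be\exp\frac{(h^*)^2}{16s^2}\le
4\,\be\exp\frac{\varphi(S_\theta)^21_{\{\theta<\infty\}}}{16s^2}\le4\sqrt2.
\]
So $h^*\le4s\sqrt{u_j}$ except with probability $6e^{-u_j}$. Consequently,
outside an event of probability $8e^{-u_j}$, whenever $R_n\subset D$ we have
\[
\Big|\max_{x\in B}\sqrt{2L(x,n)}-w_n\Big|\le Cs\sqrt{u_j+\log(2+w_n/s)}.
\]
The exceptional probabilities have sum at most $e^{-u}$. Given $n$, choose
$j$ with $2^{j-1}<\sigma_n\le2^j$. Then $R_n\subset D$ and
$u_j\le C(u+\log\log(3+\sigma_n))$, which proves the inequality of the
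theorem. Almost surely it holds with some finite $u$, and (\ref{law})
follows. $\Box$

\head{Proof of Consequence 1.1.} Form a set $B_r$ by keeping each point of
$V$ with probability $2^{-r}$, independently of everything else. Apply
Theorem 1.2 to the single points of $B_r$, with $u_r=u+2+2\log(r+2)$ in place
of $u$. Outside an event of probability $\sum_r4e^{-u_r}\le e^{-u}$, for
every $r$ its conclusion has conditional probability at least $3/4$ given the
walk, its holding times and $\Psi$.

Suppose that $Q_n(t)\ge2^r$. With conditional probability at least $1-1/e$,
the set $B_r$ contains one of the points counted by $Q_n(t)$. For a suitable
universal constant in the definition of $t'$, we have $z-\Delta(z)\ge t'$ for
all $z\ge t$. Hence $B_r$ contains one of the points counted by $Q'_n(t')$
with conditional probability at least $1-1/e-1/4>1/3$. This probability is at
most $2^{-r}Q'_n(t')$. The other implication is proved in the same way.
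$\Box$

\medskip
For the plane we need one known fact about Gaussian fields. It is a special
case of \cite[Theorem 1.2]{DRZ}.

\head{Theorem F} (Ding, Roy and Zeitouni) \textit{If centered Gaussian fields
on $\{1,\ldots,N\}^d$ have covariance $\log(N/\max(|x-y|,1))+O(1)$, uniformly
in $x,y,N$, then their expected maximum is $\sqrt{2d}\log N+O(\log\log N)$.}

\head{Proof of Consequence 1.2.} By monotonicity it suffices to consider
$n=2^j$. Put $N=\lceil\sqrt n\log n\rceil$ and
$r_n=(\log n\log\log n)^{1/2}$. Take the network on $\bz^2$ with
$\kappa=N^{-2}$ and $c=(1-N^{-2})/4$ on the edges, so that $\lambda=1$. Its
walk agrees with the simple random walk up to time $n$, except with
probability $(\log n)^{-2}$. Its free field is stationary. By the local limit
theorem,
\[
G(x,y)=\frac2\pi\log\frac N{\max(|x-y|,1)}+O(1)\qquad
\text{for }|x-y|=O(N).
\]
Use Lemma 6.1 with $u=2\log j$, Lemma 2.1(c) and the Borel--Cantelli lemma.
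With $w$ referring to this network, we get
\begin{equation}
\max_{x\in\Gamma}\sqrt{2\xi(x,n)}=w(\Gamma\cap R_n)+O(r_n)\qquad{\rm a.s.}
\label{pl}
\end{equation}

Identify the group $\Gamma$ with $\bz^d$ and let $\Pi=\{-N,\ldots,N\}^d$. By
the law of the iterated logarithm, $\Gamma\cap R_n\subset\Pi$ for large $n$.
By Theorem F,
\[
w(\Pi)=\sqrt{d/\pi}\,\log n+O(\log\log n).
\]
This proves the upper bound.

For large $j$ the walk visits $\Gamma$ at least $n^{d/2}/(\log n)^2$ times up
to time $n$. This is trivial for $d=2$. For $d=1$ the visits are the zeros of
a one-dimensional centered walk with bounded steps. Its return time exceeds
$l$ with probability $O(l^{-1/2})$. By truncation, the sum of $M$ return
times exceeds $n$ with probability $O(M/\sqrt n)$, and the Borel--Cantelli
lemma applies. Dividing by the upper bound just proved, we find that
$|\Gamma\cap R_n|\ge N^d/(\log n)^7$ for large $j$.

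Shift $\Gamma\cap R_n$ by $\lceil(\log n)^9\rceil$ independent uniform
elements of $\{-2N,\ldots,2N\}^d$. A given point of $\Pi$ is missed by all
these translates with probability at most $\exp(-(\log n)^2/C)$. So some
choice of the shifts covers $\Pi$. By stationarity and (\ref{union}),
$w(\Pi)\le w(\Gamma\cap R_n)+O(r_n)$. Now (\ref{pl}) gives the lower bound.
$\Box$

\section{Further discussions}

A condition comparing $w_n$ with $\sigma_n$ is needed for (\ref{law}). On
$\bz$ these two quantities have the same order, and the maximal local time is
not asymptotically a function of the range. In general, by Talagrand's
majorizing measure theorem \cite{T}, the order of $w_n$ can be read off from
the effective resistances between the visited points. We do not know whether
the term $\log(2+w_n/\sigma_n)$ in Theorem 1.1 can be removed.

Theorem 1.2 compares the extremes of every Lipschitz function of the square
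roots of the local times in a tuple, whether monotone or not. For example,
the Euclidean norm gives the occupation time of a set. The pair formed by one
coordinate and the Euclidean norm of the others gives the local time of a
point jointly with the occupation time of a set around it. In continuous
time, the problem of \cite{CFR} thus becomes a problem about the free field,
on any network and for any sets satisfying (\ref{rho}).

Theorem 1.3 speaks only about limit points. For general chains in discrete
time it cannot be replaced by a statement like Theorem 1.2. Take $m$ layers
of $M$ points each, arranged in a cycle. The chain starts in the first layer
and always jumps to a uniform point of the next layer, except that in the
last layer it is first killed with probability $1/M$. Then $g<2$ everywhere.
The chain makes $K$ rounds and the loops make $K'$ rounds in all, where $K$
and $K'+1$ are independent geometric variables with mean $M$. Let
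$m\to\infty$ with $M$ fixed. With probability tending to $1$, there is a
layer in which all $K+K'$ passages use the same point. Then
$\max_x\xi(x,\infty)=K$, while the maximum of $\eta$ over the range is $K'$.
For large $M$ both are typically much larger than $g$, and their ratio is not
concentrated. Whether Theorem 1.2, with $\sqrt\ell$ in place of $|\Psi|$,
holds for nonreversible chains in continuous time is left open.

\end{document}
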